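\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.9cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Prop}[Th]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Question}[Th]{Question}
\newtheorem{Rem}[Th]{Remark}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\hgt}{ht}
\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
\newcommand{\FF}{\mathbb F}
\newcommand{\KK}{\mathbb K}
\newcommand{\LL}{\mathbb L}
\newcommand{\GCal}{\mathcal G}
\newcommand{\UCal}{\mathcal U}
\newcommand{\VCal}{\mathcal V}
\newcommand{\YCal}{\mathcal Y}
\newcommand{\bi}{\mathbf i}
\newcommand{\bj}{\mathbf j}

\begin{document}

\title[Rational curves through general points]{Rational Curves through General Points in Positive Characteristic}
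\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how many general points of a rationally connected variety can be placed on one rational curve. In characteristic zero there is no limit. We prove that in characteristic $p$ every finite limit occurs: for each $m\geq2$ there is a smooth projective variety on which $m$ general points lie on an irreducible rational curve, but $m+1$ general points do not. Varieties with a finite but arbitrarily large limit exist already over $\overline{\FF}_p$. The main ingredient is a degree bound for curves of small gonality on varieties defined by Frobenius-twisted equations.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
A basic theorem of Koll\'ar, Miyaoka and Mori (\cite{KMM}) says that if two general points of a smooth complex projective variety lie on a rational curve, then so does any finite set of points. The proof smooths trees of free rational curves. In characteristic $p$ it applies to separably rationally connected varieties (\cite[IV.3.9]{Kol}), but a rationally connected variety need not contain any free curve (\cite{Shi}, see also \cite[34]{AK}). The classical examples of this phenomenon are unirational, so they still have rational curves through any number of general points. This leaves the problem of whether the passage from two general points to many is valid in characteristic $p$.

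For a projective variety $Y$ over an algebraically closed field $k$, define the \textbf{interpolation number} $\nu(Y)$ to be the supremum of the integers $m$ for which $m$ general points of $Y$ lie on a rational curve. More precisely, we ask that the generic point of $Y^m$, viewed as an $m$-tuple of points over $\overline{k(Y^m)}$, lie on the image of a morphism from $\PP^1$. Thus $Y$ is rationally connected if and only if $\nu(Y)\geq2$, and in characteristic zero the only values are $1$ and $\infty$. Our main result is that there is no such restriction in any positive characteristic:

\begin{Th}[Every interpolation number occurs; Propositions \ref{Exist}, \ref{Descent}]\label{MainExact}
Let $k$ be an algebraically closed field of characteristic $p>0$ which has infinite transcendence degree over $\FF_p$. For every integer $m\geq2$, there is a smooth projective variety $Y$ over $k$ with $\nu(Y)=m$.
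\end{Th}

The upper bound on $\nu(Y)$ comes from a degree bound. This bound applies to all curves of small gonality and needs no assumption on the ground field:

\begin{Th}[Curves of small gonality; Propositions \ref{Bounded}, \ref{Exist}]\label{MainBounded}
Let $k$ be any algebraically closed field of characteristic $p>0$, and let $m\geq2$. There is an integer $D$ such that for every $\gamma\geq1$ one can find a smooth projective variety $Y$ over $k$ and a surjection $\pi:Y\to\PP^n$, with $n>D$, satisfying the following conditions.
\begin{enumerate}
\item Over every algebraically closed extension of $k$, each curve in $Y$ of gonality at most $\gamma$ is mapped by $\pi$ to a point or onto a curve of degree at most $D$.
\item We have $m\leq\nu(Y)\leq D+1$.
\end{enumerate}
\end{Th}

If $X\dashrightarrow Y$ is dominant, separable or not, then $\nu(Y)\geq\nu(X)$. We therefore obtain:

\begin{Cor}
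Over every algebraically closed field of positive characteristic and for every $m$, there is a smooth projective variety which has a rational curve through $m$ general points, but is not dominated by any smooth projective separably rationally connected variety.
\end{Cor}

Our varieties are cut out by polynomials in the coordinates and their $q$-th powers, where $q$ is a large power of $p$. Complete intersections of this shape were studied by Cheng (\cite{Che}). He shows that the dimensions of their Fano schemes do not depend on $q$, and that the general one is unirational when the number of variables is very large. We work with far fewer variables. In this range, containing a curve of degree $r$ imposes a number of conditions which is quadratic in $r$, as long as $r$ is small compared to $q$, whereas the number of parameters is linear in $r$. This suggests Theorem \ref{MainExact}, but it says nothing about curves whose degree is large compared to $q$, and the main work is to exclude these. The results of Riedl and Woolf on rational curves in characteristic $p$ (\cite{RW}) concern general complete intersections of a given multidegree, and do not apply to equations of this special shape.

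\begin{Rem}
We let $q$ tend to infinity, so that Frobenius becomes an automorphism of an ultraproduct, as in the work of Hrushovski (\cite{Hru}). Filtering a nonstandard field by the size of heights is an idea found in \cite{RR}, and the role of linear dependence over the field of $q$-th powers is familiar from the Wronskian method (\cite{GV}). What we use is that the filtrations by height and by inseparability are independent of each other (Proposition \ref{Net}). No result from these papers is needed in the proofs.
\end{Rem}

The dimensions of our examples grow with $m$, and Theorem \ref{MainExact} uses transcendental coefficients. We do not know the answer to the following:

\begin{Question}
Is there a smooth projective surface with $2\leq\nu<\infty$? Does every value of $\nu$ occur over $\overline{\FF}_p$?
\end{Question}

\subsection*{Organization of the paper}
The varieties are defined in \S\ref{secVar}. In \S\ref{secSupp} we set up the fields in which the limit $q\to\infty$ is taken, and \S\ref{secBound} uses them to prove the degree bound. In \S\ref{secCurves} we construct rational curves and deduce the two theorems. Appendix \ref{secHilb} collects elementary estimates for Hilbert functions.

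\subsection*{Conventions}
All fields have characteristic $p$, and $q>1$ is a power of $p$. Varieties and curves are integral. The gonality of a curve is that of its normalization. A point of a variety defined over $k$ is \textbf{generic over $k$} if it lies in no proper closed subset defined over $k$. The Hilbert function of $V\subset\PP^n$ is denoted by $h_V$. Two fields are \textbf{independent} over an algebraically closed field if their composita with it are algebraically independent over it; this is equivalent to linear disjointness.

\section{The varieties}\label{secVar}
We fix $m\geq2$ for the rest of the paper and put
\[
f=3m,\qquad t_0=2f^2+1,\qquad b=t_0^2.
\]
Let $e$ be a large integer and let $a=2e$. Let $x,y$ be two sets of $n+1$ variables and $z,w$ two sets of $f+1$ variables. We write $\VCal$ for the space of forms of bidegree $(b,1)$ in $(z,w)$. Let $\Aff_n$ be the affine space over $\FF_p$ of pairs $F=(F_1,F_2)$, where each $F_d(x,y;z,w)$ is a form of multidegree $(a,a,b,1)$. Given $F$ and $q$, we define $Y_F\subset\PP^n\times\PP^f\times\PP^f$, with coordinates $(x,z_1,z_2)$, by
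\begin{equation}\label{Eqn}
F_d\bigl(x,x^{q^d};z_d,z_d^{q^d}\bigr)=0\qquad(d=1,2).
\end{equation}
Powers are taken coordinatewise. Let $\pi:Y_F\to\PP^n$ be the projection.

\begin{Lemma}\label{Smooth}
Let $n\geq1$. The map $\pi$ is surjective. For each $q$, the scheme $Y_F$ is smooth and geometrically irreducible for all $F$ in a dense open subset of $\Aff_n$.
\end{Lemma}
\begin{proof}
A geometric fiber of $\pi$ is a product of two factors, each of which is a hypersurface in $\PP^f$ or all of $\PP^f$. Hence $\pi$ is surjective and $Y_F$ is geometrically connected.

As $F_d$ varies, the $d$-th equation has an arbitrary $1$-jet at any given point $(x,z_d)$. So for general $F$ it defines a smooth hypersurface in $\PP^n\times\PP^f$. At a singular point of $Y_F$ both equations then vanish, the $z$-components of both differentials vanish, and the $x$-components are proportional. These are $2+2f+(n-1)>n+2f$ conditions on $F$, so a general $Y_F$ has no such point.
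\end{proof}

\begin{Rem}
The variables $z_d$ are needed to make $Y_F$ rationally connected. If a curve of small degree lies on a hypersurface $F(x,x^q)=0$, then $F(P,Q^q)=0$ for any two of its points $P,Q$, so it cannot join two general points. The variables $z_d$ will absorb these conditions (Lemma \ref{Model}).
\end{Rem}

\section{Supports and arrays}\label{secSupp}
\subsection{Supports}
Let $k$ be algebraically closed, and let $g$ be a nonconstant element of the perfect closure $k(s)^{\rm perf}$. Let $\iota(g)$ be the largest $Q\in p^{\mathbb Z}$ such that $g\in k(s^Q)$. The height $\hgt(g)$ is $Q$ times the degree of $g$ as a rational function of $s^Q$. Thus $\iota(g)\leq\hgt(g)$. For constants we put $\iota=\infty$ and $\hgt=0$.

Fix algebraically closed fields $k_i$, powers $q_i\to\infty$ of $p$, and a nonprincipal ultrafilter on the set of indices $i\in\mathbb N$. Let $\kappa$ be the ultraproduct of the $k_i$, and let $\KK$ be that of the $k_i(s)^{\rm perf}$. Let $\LL$ be the algebraic closure of $\KK$ in the ultraproduct of the $\overline{k_i(s)}$. The $q_i$-th power maps induce an automorphism $\sigma$ of each of $\kappa,\KK,\LL$.

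Let $\Gamma$ be the multiplicative group of positive elements in the ultrapower of $\mathbb R$, modulo those lying between $1/C$ and $C$ for some real number $C$. It is a totally ordered group. We write it additively and denote the class of $(q_i)$ by $1$, so that $1>0$. By an \textbf{interval} we mean a closed interval in $\Gamma$, possibly empty or unbounded.

\begin{Def}
The \textbf{support} of $g=(g_i)\in\KK\setminus\kappa$ is the interval whose left and right endpoints are the classes of $(\iota(g_i))$ and $(\hgt(g_i))$. Elements of $\kappa$ have empty support. For an interval $I$, let $K_I$ be the set of elements of $\KK$ with support in $I$.
\end{Def}

The value of $\iota$ on a sum, product or quotient is at least the minimum of the two values, and the height is at most the sum of the two heights. So $K_I$ is a field. We denote its algebraic closure in $\LL$ by $L_I$. In particular $L_\emptyset=\kappa$ and $L_\Gamma=\LL$.

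\begin{Prop}\label{Net}
\leavevmode
\begin{enumerate}
\item We have $\sigma L_I=L_{I+1}$.
\item For every finite tuple $v$ in $\LL$ there is a smallest interval $\supp v$ among the intervals $I$ such that $v$ lies in $L_I$. It is bounded.
\item The fields $L_I$ and $L_J$ are independent over $L_{I\cap J}$.
\end{enumerate}
\end{Prop}
\begin{proof}
Taking $q_i$-th powers multiplies $\iota$ and $\hgt$ by $q_i$, which gives (1).

Suppose that $g\in k(s)^{\rm perf}$ is a root of a monic polynomial of degree $N$ with coefficients $c_j$. Comparing poles gives $\hgt(g)\leq\sum\hgt(c_j)$. Also $\iota(g)\geq\min\iota(c_j)/N$, because $g$ has degree $Q/\iota(g)$ over $k(s^Q)$ when $Q\geq\iota(g)$. Hence $K_I$ is algebraically closed in $\KK$. So an element of $\LL$ lies in $L_I$ if and only if the coefficients of its minimal polynomial over $\KK$ lie in $K_I$. This gives (2).

Statement (3) is trivial for nested intervals. Otherwise, after exchanging and enlarging the intervals without changing their intersection, we may assume $I=(-\infty,\beta]$ and $J=[\alpha,\infty)$. It suffices to show that $K_I$ and $K_J$ are linearly disjoint over $K_{I\cap J}$.

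Let $g_1,\dots,g_N\in K_I$ be linearly dependent over $K_J$. We work in the $i$-th factor of the ultraproduct and omit $i$. The relation has coefficients in $k(s^Q)$, where the class of $Q$ is at least $\alpha$. After multiplying by a common denominator, the $g_j$ are linear combinations of monomials $s^c$ with $c\in\mathbb Z[1/p]$ and $0\leq c\leq\lambda$, where $\lambda$ is the sum of their original heights. Write
\[
g_j=\sum_{0\leq c<Q}s^cg_{jc},\qquad g_{jc}\in k[s^Q],\quad\hgt(g_{jc})\leq\lambda.
\]
The monomials $s^c$ in this sum are linearly independent over $k(s^Q)$. So the relations among the $g_j$ over $k(s^Q)$ form the kernel of the matrix $(g_{jc})$. By Cramer's rule, this kernel contains a nonzero vector with entries in $k[s^Q]$ of height at most $N\lambda$. This is a relation over $K_{I\cap J}$.
\end{proof}

The support of a point or a subvariety of $\PP^n_\LL$ is the support of a set of generators of its field of definition. For $v\in\PP^n(\LL)$, let $V_I(v)$ be the smallest closed subvariety defined over $L_I$ which contains $v$. It shrinks when $I$ grows, and it has positive dimension exactly when $\supp v\not\subset I$. Proposition \ref{Net} gives
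\[
V_I(v)=V_{I\cap\supp v}(v),\qquad\sigma V_I(v)=V_{I+1}(\sigma v).
\]

\subsection{Arrays of conjugates}
We now use independence to turn one solution of an equation over $\kappa$ into many. A \textbf{cut} is a half-line $[\alpha,\infty)$ or $(-\infty,\beta]$ together with a positive integer, called its size.

\begin{Lemma}\label{Array}
Let $H_1,\dots,H_N$ be cuts of sizes $n_1,\dots,n_N$, and let $\mathcal I$ be a finite set of intervals. There are an algebraically closed field $\Omega\supset\kappa$ and $\kappa$-embeddings $\theta_\bi:\LL\to\Omega$, indexed by $\bi\in\prod_c\{1,\dots,n_c\}$, with the following properties.
\begin{enumerate}
\item If an interval $I$ lies in $H_c$ for every $c$ with $i_c\neq j_c$, then $\theta_\bi=\theta_\bj$ on $L_I$.
\item For all $I\in\mathcal I$, all $c$ and all $\bi$, the field $\theta_\bi(\LL)$ is independent over $\theta_\bi(L_{I\cap H_c})$ of the compositum of the fields $\theta_\bj(L_I)$ with $j_c\neq i_c$.
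\end{enumerate}
\end{Lemma}
\begin{proof}
Choose finite decreasing chains $(I_\mu)$ and $(J_\rho)$ running from $\Gamma$ to $\emptyset$, whose other members have the forms $[\alpha,\infty)$ and $(-\infty,\beta]$ respectively. We choose them so that each $H_c$ and each member of $\mathcal I$ equals some $I_\mu\cap J_\rho$. Put $L_{\mu\rho}=L_{I_\mu\cap J_\rho}$, and let $T_{\mu\rho}$ be a transcendence basis of $L_{\mu\rho}$ over the compositum of $L_{\mu+1,\rho}$ and $L_{\mu,\rho+1}$. These two fields are linearly disjoint over $L_{\mu+1,\rho+1}$. By descending induction, the sets $T_{\mu'\rho'}$ with $\mu'\geq\mu$ and $\rho'\geq\rho$ together form a transcendence basis of $L_{\mu\rho}$ over $\kappa$.

Say that $\bi$ and $\bj$ are $(\mu,\rho)$-equivalent if $I_\mu\cap J_\rho\subset H_c$ whenever $i_c\neq j_c$. Take one copy of $T_{\mu\rho}$ for each equivalence class, and let $\Omega$ be an algebraic closure of the field freely generated over $\kappa$ by all these copies.

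We define $\theta_\bi$ on $L_{\mu\rho}$ by descending induction, in a way which depends only on the $(\mu,\rho)$-class of $\bi$. The embeddings already defined give a homomorphism
\[
L_{\mu+1,\rho}\otimes_{L_{\mu+1,\rho+1}}L_{\mu,\rho+1}\longrightarrow\Omega.
\]
It is injective, since the source is a domain and a transcendence basis is sent to algebraically independent elements. Send $T_{\mu\rho}$ to the copy attached to $\bi$, and extend to the algebraic closure.

Property (1) holds by construction. For (2), each of the two fields is algebraic over a union of copies of the sets $T_{\mu\rho}$. A copy can occur in both unions only if $I_\mu\cap J_\rho\subset I\cap H_c$.
\end{proof}

We call $(\theta_\bi)$ an \textbf{array}. It is always understood that $\mathcal I$ contains $\Gamma$ and the finitely many intervals named in the argument at hand. By (1), if a point or a variety $V$ has support in $H_c$, then $\theta_\bi V$ does not depend on $i_c$. The next lemma goes in the opposite direction.

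\begin{Lemma}\label{Separate}
Fix an array, an index $\bi$, a cut $H=H_c$ and a point $v$ of a projective space over $\LL$.
\begin{enumerate}
\item Let $\Sigma$ be a set of points of the form $\theta_\bj v$ with $j_c\neq i_c$. If $|\Sigma|<h_{V_H(v)}(e)$, then some form of degree $e$ vanishes on $\Sigma$ but not at $\theta_\bi v$.
\item Let $V=V_I(v)$ with $I\in\mathcal I$. If $\supp V\not\subset H$ and $j_c\neq i_c$, then $\theta_\bi v\notin\theta_\bj V$. In particular, if $\supp v\not\subset H$ and $j_c\neq i_c$, then $\theta_\bi v\neq\theta_\bj v$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Let $E$ be the compositum of $\theta_\bi(L_{I\cap H})$ and all $\theta_\bj(L_I)$ with $j_c\neq i_c$. By Lemma \ref{Array}(2), the point $\theta_\bi v$ is generic in $\theta_\bi V_{I\cap H}(v)$ over $E$.

For (1), take $I=\Gamma$ and choose a form over $E$ which vanishes on $\Sigma$ but not on all of $\theta_\bi V_H(v)$. For (2), if $\theta_\bi v\in\theta_\bj V$, then $\theta_\bj V\supset\theta_\bi V_{I\cap H}(v)\supset\theta_\bi V$. Comparing dimensions gives $V=V_{I\cap H}(v)$, so $\supp V\subset H$.
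\end{proof}

\section{The degree bound}\label{secBound}
This section proves the following statement.

\begin{Prop}\label{Bounded}
Let $K\geq1$. There are integers $D$ and $e_0$, depending only on $m$ and $K$, with the following property. For all $e\geq e_0$, $1\leq n\leq Ka^2$ and $\gamma\geq1$, there are an integer $q_0$ and a dense open subset $U\subset\Aff_n$ such that
\[
\deg\pi(C)\leq D\qquad\text{and}\qquad a^2\leq Dn
\]
whenever $q\geq q_0$, the field $k$ is algebraically closed, $F\in U(k)$, and $C\subset Y_F$ is a curve of gonality at most $\gamma$ which is not contracted by $\pi$.
\end{Prop}

In this section, implied constants depend only on $m$ and $K$, and $e$ is large compared to them. Until the last paragraph we work in the setting of \S\ref{secSupp}. We assume that $F\in\Aff_n(\kappa)$ has algebraically independent coefficients over $\FF_p$, and that $(x,z_1,z_2)$ is a point over $\LL$ satisfying
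\[
F_d(x,\sigma^dx;z_d,\sigma^dz_d)=0\qquad(d=1,2).
\]
We also assume that $x$ is not defined over $\kappa$, and write $\supp x=[\ell,u]$.

\subsection{Counting conditions}
Fix $d\in\{1,2\}$, and put $y=\sigma^dx$ and $z=z_d$. Write the support of the triple $(x,y,z)$ as $[\ell',u'+d]$. Given some cuts, which we call the \textbf{main cuts}, we always add the two \textbf{auxiliary cuts}
\[
H'=[\ell'+d,\infty),\qquad H''=(-\infty,u'],
\]
each of size $t_0$, and form an array. So there are $b$ embeddings for each value of the main indices. The array is \textbf{separated} if for every $\bi$ there is a form of bidegree at most $(a-b,a-b)$ which is nonzero at $\theta_\bi(x,y)$, and which vanishes at $\theta_\bj(x,y)$ whenever $\bj$ differs from $\bi$ in a main index.

The following lemma eliminates $z$ from the problem.

\begin{Lemma}\label{Count}
Let $N$ be the product of the sizes of the main cuts. Let $\tau$ be the transcendence degree over $\FF_p$ of the field generated by all the points $\theta_\bi x$ and $\theta_\bi y$. If the array is separated, then $N\leq\tau$.
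\end{Lemma}
\begin{proof}
Let $\Lambda\subset\PP^f$ be the linear span of $V_{H''}(z)$, and let $r$ be its dimension. It contains $z$ and has support in $[\ell',u']$. The space $\sigma^d\Lambda$ is the span of $V_{(-\infty,u'+d]}(\sigma^dz)$. The linear form $F_d(x,y;z,\cdot)$ is defined over $L_{(-\infty,u'+d]}$ and vanishes at $\sigma^dz$, so it vanishes on $\sigma^d\Lambda$. Since $\theta_\bi$ fixes $F$, we obtain
\begin{equation}\label{Conditions}
F_d(\theta_\bi x,\theta_\bi y;\theta_\bi z,\cdot)=0\quad\text{on }\theta_\bi\sigma^d\Lambda\qquad\text{for all }\bi.
\end{equation}

We claim that these $Nb(r+1)$ linear conditions on $F_d$ are independent. The support of $(x,y,z)$ lies in neither auxiliary cut. By Lemma \ref{Separate}(2), the $b$ triples $\theta_\bi(x,y,z)$ with given main indices are distinct. Each of them is separated from the others by a product of $b-1$ linear forms. Multiply this product by the form in the definition of a separated array, and by further linear forms which are nonzero at the triple. We get a form of multidegree $(a,a,b)$ which is nonzero at $\theta_\bi(x,y,z)$ and vanishes at all the other triples. Multiplying by linear forms in $w$ proves the claim.

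Let $E$ be the field generated by all the points and linear spaces in \eqref{Conditions} and by the $\theta_\bi\Lambda$. The coefficients of $F_d$ are algebraically independent and satisfy $Nb(r+1)$ independent linear equations over $E$. So $E$ has transcendence degree at least $Nb(r+1)$.

On the other hand, $\supp\Lambda\subset H''$ and $\supp\sigma^d\Lambda\subset H'$. For given main indices there are thus at most $2t_0$ linear spaces, each depending on at most $f^2$ parameters. There are also $b$ points $\theta_\bi z$, each lying in one of these $r$-dimensional spaces. Hence
\[
Nb(r+1)\leq\tau+N(2t_0f^2+br).
\]
Since $b-2t_0f^2=t_0\geq1$, the lemma follows.
\end{proof}

\subsection{Proof of the degree bound}
\begin{Prop}\label{Constant}
The point $x$ lies on a curve of degree $O(1)$ defined over $\kappa$, and $a^2=O(n)$.
\end{Prop}
\begin{proof}
We abbreviate $h_V(e)$ to $h(V)$. For $d=1,2$ put
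\[
A_d=V_{[\ell+d,\infty)}(x),\qquad B_d=V_{(-\infty,u-d]}(x).
\]
These varieties have positive dimension, and $B_1\subset B_2$. When we say on which indices an object depends, we list only main indices. The auxiliary indices contribute a factor of at most $b$ to each count.

\emph{Step 1: $h(A_2)$ or $h(B_2)$ is $O(e^2)$.}
Take $d=2$ and the cuts $[\ell+2,\infty)$ and $(-\infty,u]$, of sizes $M$ and $M'$. Then $\theta_\bi x$ depends only on $i_1$ and $\theta_\bi y$ only on $i_2$. So there are at most $bM$ and $bM'$ of these points. Since $V_{(-\infty,u]}(y)=\sigma^2B_2$, Lemmas \ref{Separate}(1) and \ref{Count} give
\begin{equation}\label{Rectangle}
MM'\leq\tau\qquad\text{if }bM\leq h(A_2)\text{ and }bM'\leq h(B_2).
\end{equation}
As $\tau\leq bn(M+M')$, we cannot take $M=M'=3bn$. Hence $h(A_2)$ or $h(B_2)$ is less than $3b^2n=O(e^2)$.

Steps 2 and 3 use the pair $(x,\sigma x)$ only through \S\ref{secSupp} and the conclusion of Lemma \ref{Count}. They remain valid if we reverse the order of $\Gamma$, replace $\sigma$ by $\sigma^{-1}$ and exchange the two members of the pair. This replaces $B_2$ by $\sigma A_2$. Step 4 uses only \eqref{Rectangle}, which is symmetric. We may therefore assume that $B:=B_2$ satisfies $h(B)=O(e^2)$. Let $r$ be the dimension of its linear span. Note that $\supp B\subset[\ell,u-2]$.

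\emph{Step 2: $\deg B=O(1)$.}
By Lemma \ref{Hilb}(2), we have $\dim B\leq2$, and the claim holds if $B$ is a surface. Suppose that $B$ is a curve. Then $B_1=B$. Put $t=2b+1$ and $M=\lfloor h(B)/(bt)\rfloor$. Take $d=1$ and the cuts
\[
[\ell+1,\infty),\qquad(-\infty,u-1],\qquad(-\infty,u],
\]
of sizes $t,M,M$. The point $\theta_\bi x$ depends only on $(i_1,i_2)$, and $\theta_\bi y$ only on $(i_2,i_3)$.

Given $\bi$, Lemma \ref{Separate} provides the following forms, none of which vanishes at $\theta_\bi(x,y)$:
\begin{itemize}
\item a form of degree $e$ vanishing at the points $\theta_\bj x$ with $j_2\neq i_2$, of which there are fewer than $btM\leq h(B_1)$;
\item a form of degree $e$ vanishing at the points $\theta_\bj y$ with $j_2=i_2$ and $j_3\neq i_3$, of which there are fewer than $bM\leq h(\sigma B_1)$;
\item a product of at most $bt$ linear forms vanishing at the points $\theta_\bj x$ with $j_2=i_2$ and $j_1\neq i_1$.
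\end{itemize}
Their product shows that the array is separated.

The curve $\theta_\bi B$ depends only on $i_1$, and $\theta_\bi\sigma B$ depends on no main index. So we have at most $btM+bM^2$ points, lying on at most $2bt$ curves. Lemmas \ref{Count} and \ref{Cost}(2) give
\[
tM^2\leq2bt\bigl(n(r+1)+rh(B)\bigr)+2(btM+bM^2).
\]
We have $h(B)=O(M)$, and $r=O(M/e)$ by Lemma \ref{Hilb}(1). Since $t-2b=1$, we obtain $M^2=O(eM+M^2/e)$. Thus $h(B)=O(e)$, and $\deg B=O(1)$ by Lemma \ref{Hilb}(2).

In both cases $r=O(1)$, by Lemma \ref{Hilb}(1).

\emph{Step 3: $B$ is defined over $\kappa$.}
Suppose that $\supp B=[\alpha,\beta]$ is nonempty, so that $\ell\leq\alpha\leq\beta\leq u-2$. Take $d=1$ and four cuts, each of size $t=\lfloor e/(b(\deg B+1))\rfloor$:
\[
H_1=[\alpha+1,\infty),\qquad H_2=(-\infty,\beta],\qquad H_4=(-\infty,u],
\]
\[
H_3=\begin{cases}[\min(\alpha,\ell+1),\infty)&\text{if }\alpha>\ell,\\(-\infty,u-1]&\text{if }\alpha=\ell.\end{cases}
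\]
The supports are placed as follows:
\begin{itemize}
\item $\supp B$ lies in $H_2,H_3,H_4$, but not in $H_1$;
\item $\supp\sigma B$ lies in $H_1,H_3,H_4$, but not in $H_2$;
\item $\supp x$ lies in $H_4$, but not in $H_3$;
\item $\supp y$ lies in $H_3$ if $\alpha>\ell$ and in $H_1$ if $\alpha=\ell$, but not in $H_4$.
\end{itemize}

Fix $\bi$. By Lemma \ref{Separate}(2), the point $\theta_\bi x$ lies on none of the varieties $\theta_\bj B$ with $j_1\neq i_1$. It also differs from the points $\theta_\bj x$ with $(j_1,j_2)=(i_1,i_2)$ and $j_3\neq i_3$. There are at most $bt$ such varieties and at most $bt$ such points. By Lemma \ref{Hilb}(3), some form of degree at most $bt(\deg B+1)\leq e$ vanishes on all of them but not at $\theta_\bi x$.

We have $\sigma B=V_{(-\infty,u-1]}(y)$. So in the same way, some form of degree at most $e$ is nonzero at $\theta_\bi y$, vanishes on the $\theta_\bj\sigma B$ with $j_2\neq i_2$, and vanishes at the $\theta_\bj y$ with $(j_1,j_2,j_3)=(i_1,i_2,i_3)$ and $j_4\neq i_4$. The product of the two forms shows that the array is separated.

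Each of $\theta_\bi x$ and $\theta_\bi y$ depends on only three indices. So we have at most $2bt^3$ points, lying in at most $2bt$ linear spaces of dimension $r$. Lemmas \ref{Count} and \ref{Cost}(1) give
\[
t^4\leq2btn(r+1)+2bt^3r=O(t^3),
\]
because $n=O(e^2)=O(t^2)$. This is false for large $e$.

\emph{Step 4: conclusion.}
Return to the array of Step 1, with $M=\lfloor e/b\rfloor$ and $M'=\lfloor h(B)/b\rfloor\geq M$. By Step 3, all the points now lie on $B$ or on $\sigma^2B$. So \eqref{Rectangle} gives
\[
MM'\leq2n(r+1)+2brM'.
\]
Hence $e\,h(B)=O(n)=O(e^2)$. It follows that $B$ is a curve. Since $h(B)>e$, it also follows that $a^2=O(n)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Bounded}]
Let $D$ bound both implied constants in Proposition \ref{Constant}. Fix $e,n,\gamma$, and suppose that no $q_0$ and $U$ work. Enumerate the nonzero polynomials on $\Aff_n$ with coefficients in $\FF_p$. For each $i$ there is then a counterexample $(q_i,k_i,F^{[i]},C_i)$ such that $q_i\geq i$ and the first $i$ polynomials are nonzero at $F^{[i]}$. The resulting $F\in\Aff_n(\kappa)$ has algebraically independent coefficients.

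The function field of $C_i$ is an extension of $k_i(s)$ of degree at most $\gamma$. So the generic points of the $C_i$ define a point $(x,z_1,z_2)$ over $\LL$, and $x$ is not defined over $\kappa$. By Proposition \ref{Constant}, we have $a^2\leq Dn$, and $x$ lies on a curve over $\kappa$ of degree at most $D$. Spread this curve out over a finitely generated subring of $\kappa$ and pass to the factors of the ultraproduct. We find that $\deg\pi(C_i)\leq D$ for almost all $i$, a contradiction.
\end{proof}

\section{Construction of rational curves}\label{secCurves}
In this section $q$ is fixed, and a superscript $(d)$ means that coordinates or coefficients are raised to the power $q^d$. All the constants, and all the lower bounds on $a$, are independent of $q$. We number the variables as $x_1,\dots,x_{n+1}$ and denote the coordinate points by $P_1,\dots,P_{n+1}$.

\subsection{Prescribing the equations along a curve}
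Let $k$ be algebraically closed. Let $r\geq m$, and let $C\subset\PP^r$ be a curve which spans $\PP^r$ and contains $P_1,\dots,P_m$. Let $R$ be its homogeneous coordinate ring and $R^{(d)}$ that of $C^{(d)}$. Put
\[
W=\langle x_{m+1},\dots,x_{r+1}\rangle\subset R_1,\qquad\GCal=\bigoplus_{d=1,2}R_a\otimes R_a^{(d)}\otimes\VCal.
\]
An element $G\in\GCal$ defines $Y_G\subset C\times\PP^f\times\PP^f$ by the equations \eqref{Eqn}.

Let $\Phi$ be the variety of injective linear maps $\varphi:k^{r+1}\to k^{n+1}$ which fix the first $m$ basis vectors. For $F\in\Aff_n$, let $\varphi^*F\in\GCal$ have the components $F_d(\varphi x,\varphi^{(d)}y;z,w)$. Then $\varphi$ identifies $Y_{\varphi^*F}$ with $\pi^{-1}(\varphi(C))\subset Y_F$.

Given $F^0\in\Aff_{m-1}(k)$, let $\Aff_n(F^0)$ be the affine space of those $F$ which restrict to $F^0$ on the span of the first $m$ basis vectors. Put
\[
\GCal'=\bigoplus_dWR_{a-1}\otimes R_a^{(d)}\otimes\VCal,\qquad\GCal''=\bigoplus_dR_a\otimes(WR_{a-1})^{(d)}\otimes\VCal,
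\]
and $\GCal(F^0)=F^0+\GCal'+\GCal''$. For each $\varphi\in\Phi$, the map $F\mapsto\varphi^*F$ is an affine surjection $\Aff_n(F^0)\to\GCal(F^0)$. Indeed, a change of coordinates reduces this to the case of the standard inclusion $\varphi_0$.

\begin{Lemma}\label{Dominant}
Given $D$, there is a constant $D'$ such that the following holds for all large $a$. Suppose that $\deg C\leq D$, that $Z\subset\GCal(F^0)$ is a locally closed subvariety of codimension $c$, and that
\[
n\geq\frac c{r+1-m}+D'a.
\]
Then for general $F\in\Aff_n(F^0)$ there is $\varphi\in\Phi$ with $\varphi^*F\in Z$.
\end{Lemma}
\begin{proof}
Implied constants depend on $m$ and $D$. We have $r\leq D$ and $\dim R_a\leq Da+1$. The curves $C$ form a bounded family, so for large $a$ we have $\dim R_a/hR_{a-1}=\deg C$ for every nonzero $h\in W$. In particular, the space $\mathcal Q=(\GCal'+\GCal'')/\GCal'$ has dimension $O(a)$.

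Intersect $Z$ with a coset of $\GCal'$ which meets it, and replace $Z$ by the smooth locus of a reduced component of the intersection. Now $Z\subset G_0+\GCal'$ with $G_0\in Z$, and the tangent space $T$ of $Z$ at $G_0$ has codimension $c_1\leq c$ in $\GCal'$. The set of pairs $(\varphi,F)$ with $\varphi^*F\in Z$ is irreducible of codimension $c_1+\dim\mathcal Q$ in $\Phi\times\Aff_n(F^0)$. To show that it dominates $\Aff_n(F^0)$, it suffices to find one $F$ whose fiber contains $\varphi_0$ and has codimension $c_1+\dim\mathcal Q$ in $\Phi$ there.

Let $\UCal=\bigoplus_dR_{a-1}\otimes R_a^{(d)}\otimes\VCal$. We first find $g_1,\dots,g_N\in\UCal$ such that
\begin{equation}\label{Greedy}
T+\sum_jWg_j=\GCal',\qquad N\leq\frac c{r+1-m}+O(a).
\end{equation}
Let $T'\subset\GCal'$ be a subspace, and suppose that for no $g\in\UCal$ is the map $W\to\GCal'/T'$, $h\mapsto hg$, injective. Then $\{([h],g):hg\in T'\}\subset\PP(W)\times\UCal$ surjects onto $\UCal$. So its fiber over some $[h]$ has codimension at most $r$ in $\UCal$. Since $h\UCal$ has codimension $O(a)$ in $\GCal$, so does $T'$. Thus, starting from $T$, each new $g_j$ can be chosen to lower the codimension by $\dim W=r+1-m$, until the codimension is $O(a)$. After that, each new $g_j$ can be chosen to lower it by at least one. This proves \eqref{Greedy}.

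Next choose a basis of $\mathcal Q$ consisting of classes of products $g'_jh_j^{(d)}$, where $h_j\in W$ and $g'_j\in R_a\otimes R_{a-1}^{(d)}\otimes\VCal$, with $d$ depending on $j$. For suitable $D'$ we have $n-r\geq N+\dim\mathcal Q$. So we can attach distinct indices $i(j),i'(j)>r+1$ to the $g_j$ and the $g'_j$. Lift $G_0$ to an element of $\Aff_r(F^0)$, lift $g_j$ and $g'_j$ to forms in the first $r+1$ variables, and put
\[
F=G_0+\sum_jx_{i(j)}g_j+\sum_jy_{i'(j)}g'_j.
\]

The condition $\varphi^*F\in Z$ says that $\varphi^*F-G_0$ vanishes in $\mathcal Q$, and that its image under a fixed linear projection onto $\GCal'$ lies in $Z-G_0$. Modulo $W$, the vector $\varphi x$ does not depend on $\varphi$. So each coordinate of the class in $\mathcal Q$ is a polynomial in the entries of $\varphi^{(d)}$, and hence the $q^d$-th power of a polynomial in the entries of $\varphi$. Taking these roots, we obtain a morphism
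\[
\psi:\Phi\longrightarrow k^{\dim\mathcal Q}\times\GCal'
\]
such that the fiber over $F$ is, as a set, the inverse image of $0\times(Z-G_0)$.

Add $\epsilon h$, with $h\in W$, to the $i(j)$-th coordinate of $\varphi_0$. This changes $\varphi_0^*F=G_0$ by $\epsilon hg_j$. Adding $\epsilon h_j$ to the $i'(j)$-th coordinate changes it by $\epsilon^{q^d}g'_jh_j^{(d)}$. So the image of $d\psi$ at $\varphi_0$ contains $0\times Wg_j$ for all $j$, as well as $k^{\dim\mathcal Q}\times0$. By \eqref{Greedy}, the map $\psi$ is transversal to $0\times(Z-G_0)$ at $\varphi_0$, and the fiber has the required codimension.
\end{proof}

\subsection{A section through $m$ points}
Choose distinct $s_1,\dots,s_m\in k$, and let $\lambda_i$ be the polynomial of degree $m-1$ with $\lambda_i(s_j)=\delta_{ij}$. In the next lemma, $r=m$ and $C$ is the rational normal curve parametrized by
\[
s\longmapsto\Bigl(\lambda_1(s),\dots,\lambda_m(s),\prod_i(s-s_i)\Bigr).
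\]

\begin{Lemma}\label{Model}
Let $a$ be large in terms of $m$. Let $F^0\in\Aff_{m-1}(k)$, and let $\xi_i\in Y_{F^0}(k)$ be a point over $P_i$ for $1\leq i\leq m$. There is $G\in\GCal(F^0)$ such that $Y_G\to C$ has a section through $\xi_1,\dots,\xi_m$.
\end{Lemma}
\begin{proof}
The two values of $d$ can be treated separately, so we fix one. Put $t_j=s_j^{q^d}$ and $\Psi_{ij}=F^0_d(P_i,P_j;\cdot,\cdot)\in\VCal$, where $P_i$ stands for the $i$-th basis vector. The $d$-th component of $G$ is a $\VCal$-valued polynomial $G(s,t)$ of degree at most $am$ in each variable. Membership in $\GCal(F^0)$ means that $G(s_i,t_j)=\Psi_{ij}$ for all $i,j$.

Let $v_{ii}\in k^{f+1}$ represent the $z_d$-coordinate of $\xi_i$. We choose vectors $v_{ij}$ for $i\neq j$ such that $v_{i1},\dots,v_{im}$ are linearly independent for each $i$, and
\[
\Psi_{ij}\bigl(v_{ij},v_{jl}^{(d)}\bigr)=0\qquad\text{for all }i,j,l.
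\]
The equations with $i=j=l$ hold by assumption. Each of the others involves two different vectors, at least one of which is still to be chosen. Choose the vectors one at a time. Each must satisfy at most $2m$ homogeneous equations with the earlier ones. Their zero set in $\PP^f$ has dimension at least $f-2m=m$, so it is not contained in the span of $m-1$ points. Thus the choice is possible.

Put
\[
v_l(s)=\sum_i\lambda_i(s)v_{il},\qquad v(s,t)=\sum_l\lambda_l^{(d)}(t)v_l(s),
\]
so that $v(s_i,t_j)=v_{ij}$. Consider the following linear equations for $G$:
\begin{equation}\label{Linear}
G(s,t)\bigl(v(s,t),v_l^{(d)}(t)\bigr)=0\qquad(1\leq l\leq m).
\end{equation}
Their coefficients are polynomials of degree bounded in terms of $m$. At $(s_i,t_j)$ the system has rank $m$, and $\Psi_{ij}$ is a solution. By Cramer's rule there is a polynomial solution $G_{ij}$, of degree bounded in terms of $m$, which takes the value $\Psi_{ij}$ at this point. We set $G=\sum_{i,j}\lambda_i(s)\lambda_j^{(d)}(t)G_{ij}$. It has the required values, and the required degree when $a$ is large.

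Finally, let $z_d(s)=v(s,s^{q^d})$, so that $z_d(s_i)=v_{ii}$. Its coordinatewise $q^d$-th power is a linear combination of the vectors $v_l^{(d)}(s^{q^d})$. So \eqref{Linear} shows that $z_d(s)$ satisfies the $d$-th equation of $Y_G$. The resulting rational section extends over $C$.
\end{proof}

\subsection{Proofs of the main results}
Let $\nu_n$ be the interpolation number of $Y_F$ for $F$ generic in $\Aff_n$. For $j\leq n+1$, let $\YCal_{j,n}$ be the variety over $\overline{\FF}_p$ of tuples $(F,\xi_1,\dots,\xi_j)$, where $\xi_i\in Y_F$ lies over $P_i$. It is a vector bundle over $(\PP^f)^{2j}$, and it is the product of $\YCal_{j,j-1}$ with an affine space.

We have $\nu_n\geq j$ if and only if the points $\xi_i$ of a generic element of $\YCal_{j,n}$ lie on a rational curve in $Y_F$. To see this, let $g\in\mathrm{GL}_{n+1}$ act on $x$ by $g$, and on the variable $y$ of $F_d$ by $g^{(d)}$. Then $\mathrm{GL}_{n+1}\times\YCal_{j,n}$ surjects onto the space of all tuples $(F,\xi_1,\dots,\xi_j)$ for which the $\pi(\xi_i)$ are linearly independent. By Lemma \ref{Smooth}, the generic point of that space consists of a generic $F$ and a generic point of $Y_F^j$.

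From now on, $K=3m^2\dim\VCal$, and $D$ is given by Proposition \ref{Bounded}.

\begin{Prop}\label{Exist}
If $a$ is large and $n=Ka^2$, then $\nu_n\geq m$ for every $q$.
\end{Prop}
\begin{proof}
Let $(F^0,\xi_1,\dots,\xi_m)$ be a generic point of $\YCal_{m,m-1}$, defined over an algebraically closed field $k$. Take $C$ and $G$ as in Lemma \ref{Model}. We apply Lemma \ref{Dominant} to $Z=\{G\}$, whose codimension is at most $2(am+1)^2\dim\VCal$. Its hypothesis holds for large $a$. So for $F\in\Aff_n(F^0)$ generic over $k$, the $\xi_i$ lie on a rational curve in $Y_F$. The tuple $(F,\xi_1,\dots,\xi_m)$ is generic in $\YCal_{m,n}$.
\end{proof}

It remains to show that the sequence $\nu_n$ cannot jump over $m$.

\begin{Prop}\label{Descent}
Let $a$ be large, and let $q$ be large in terms of $a$. If $1\leq n\leq Ka^2$ and $\nu_n\geq m+1$, then $n\geq2$ and $\nu_{n-1}\geq m$.
\end{Prop}
\begin{proof}
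We take $q$ so large that Proposition \ref{Bounded} applies with $\gamma=1$ to every $n\leq Ka^2$. Since $\nu_n\geq2$, it gives $n\geq a^2/D$. In particular $n>m$.

Let $(F,\xi_1,\dots,\xi_{m+1})$ be generic in $\YCal_{m+1,n}$, and choose a rational curve through the $\xi_i$. Its image $C'\subset\PP^n$ has degree at most $D$, and spans a linear space of dimension $r$ with $m\leq r\leq D$. Choose an isomorphism $\varphi$ from $k^{r+1}$ onto this span which fixes the first $m+1$ basis vectors; here $k$ is an algebraically closed field over which everything is defined. Put $C=\varphi^{-1}(C')$. The entries of $\varphi$ generate a field of transcendence degree at most $(r-m)(n+1)$.

Let $F^0\in\Aff_{m-1}$ be the restriction of $F$, and let $k_1\subset k$ be the algebraic closure of the field generated by $F^0,\xi_1,\dots,\xi_m$. The map $\YCal_{m+1,n}\to\YCal_{m,n}$ is surjective, so $F$ is generic in $\Aff_n(F^0)$ over $k_1$. Let $k_2$ be the algebraic closure of the field of definition of $C$ over $k_1$. Since $C$ belongs to a bounded family, $k_2$ has transcendence degree $O(1)$ over $k_1$.

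Let $Z_0\subset\GCal(F^0)$ be the smallest closed subvariety over $k_2$ containing $\varphi^*F$, and let $c$ be its codimension. Its inverse image in $\Aff_n(F^0)$ has codimension $c$, is defined over $k_2(\varphi)$, and contains $F$. Hence
\[
c\leq(r-m)(n+1)+O(1).
\]
The points $\xi_1,\dots,\xi_m$ lie on a rational curve in $Y_{\varphi^*F}$. By spreading out, they lie on a rational curve in $Y_G$ for all geometric points $G$ of a dense open subset $Z\subset Z_0$. Since $r+1-m\leq D$ and $n\geq a^2/D$, we have
\[
\frac c{r+1-m}+D'a\leq\Bigl(1-\frac1D\Bigr)(n+1)+O(a)\leq n-1
\]
for large $a$. So Lemma \ref{Dominant} applies over $k_2$, with $n-1$ in place of $n$. For $F'\in\Aff_{n-1}(F^0)$ generic over $k_2$, it gives a rational curve in $Y_{F'}$ through $\xi_1,\dots,\xi_m$. The tuple $(F',\xi_1,\dots,\xi_m)$ is generic in $\YCal_{m,n-1}$, so $\nu_{n-1}\geq m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainExact}]
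Choose $a$ and then $q$ so that Propositions \ref{Exist} and \ref{Descent} hold. Let $n\geq1$ be minimal with $\nu_n\geq m$. The first proposition gives $n\leq Ka^2$, and the second then gives $\nu_n=m$. By the assumption on $k$, there is $F\in\Aff_n(k)$ with algebraically independent coefficients. The variety $Y_F$ is smooth by Lemma \ref{Smooth}. Interpolation numbers do not change under extension of algebraically closed fields, so $\nu(Y_F)=m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainBounded}]
Choose $a$ large, with $n=Ka^2>D$. Let $q_0$ and $U$ be given by Proposition \ref{Bounded} for $\gamma$, and take $q\geq q_0$. The rational curve of Proposition \ref{Exist} spreads out over a dense open subset of the space of tuples $(F,\xi_1,\dots,\xi_m)$, and this subset meets $Y_F^m$ for general $F$. Together with Lemma \ref{Smooth}, this gives a dense open subset of $U$ over which $Y_F$ is a smooth variety with $\nu(Y_F)\geq m$. Let $F$ be any $k$-point of it.

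Condition (1) holds by Proposition \ref{Bounded}. A curve of degree at most $D$ spans a linear space of dimension at most $D$, whereas $D+2$ general points of $\PP^n$ are linearly independent. Hence $\nu(Y_F)\leq D+1$.
\end{proof}

\appendix
\section{Hilbert functions and transcendence degrees}\label{secHilb}
Let $V\subset\PP^n$ be a closed subvariety of dimension $\delta\geq1$ over an algebraically closed field, and let $r$ be the dimension of its linear span.

\begin{Lemma}\label{Hilb}
\leavevmode
\begin{enumerate}
\item We have $h_V(e)\geq er+1$ and $r<\deg V+\delta$.
\item For $1\leq j\leq\min(\deg V,e)$ we have $h_V(e)\geq\sum_{i=0}^{j-1}\binom{e-i+\delta}{\delta}$. Consequently, if $\delta_0\in\{1,2\}$, if $h_V(e)\leq Ce^{\delta_0}$ and if $e$ is large in terms of $C$, then $\delta\leq\delta_0$. When $\delta=\delta_0$, the degree of $V$ is bounded in terms of $C$.
\item For each point outside $V$, some form of degree $\deg V$ vanishes on $V$ but not at this point.
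\end{enumerate}
\end{Lemma}
\begin{proof}
Take the lexicographic valuation with values in $\mathbb Z^\delta$ given by local coordinates at a smooth point of $V$. Linear forms take $r+1$ distinct values. In an ordered group, the sums of $e$ of these values include at least $er+1$ distinct elements. This gives the first inequality in (1), and the second is the classical lower bound for the degree of a nondegenerate variety.

For (2), the case of a linear space is clear. Otherwise a general linear projection maps $V$ birationally onto a hypersurface of the same degree in $\PP^{\delta+1}$, and $h_V$ is at least the Hilbert function of this hypersurface. This gives the inequality. The consequences follow by taking $j=1$, and then $j$ a large constant.

For (3), take the cone over such a projection, chosen so that it does not contain the given point.
\end{proof}

\begin{Lemma}\label{Cost}
Let $\tau$ be the transcendence degree over $\FF_p$ of the field generated by $N$ points of $V$.
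\begin{enumerate}
\item We have $\tau\leq n(r+1)+rN$.
\item If $h_V(e)<\binom{e+3}3$, then $\tau\leq n(r+1)+rh_V(e)+2N$.
\end{enumerate}
\end{Lemma}
\begin{proof}
The span of $V$ depends on at most $n(r+1)$ parameters, and each point in it on $r$ more. This gives (1).

For (2), choose $h_V(e)$ points of $V$ which impose independent conditions on forms of degree $e$. Let $E$ be the algebraic closure of the field they generate, whose transcendence degree is bounded by (1). A form of degree $e$ vanishes at these points exactly when it vanishes on $V$. Let $V'$ be an irreducible component, containing $V$, of the common zero set of these forms. It is defined over $E$ and satisfies $h_{V'}(e)=h_V(e)$, so $\dim V'\leq2$ by Lemma \ref{Hilb}(2). Thus each of the $N$ points has transcendence degree at most $2$ over $E$.
\end{proof}

\begin{thebibliography}{KMM92}
\bibitem[AK02]{AK} C.~Araujo and J.~Koll\'ar, \emph{Rational curves on varieties}, arXiv:math/0203173.
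\bibitem[Che25]{Che} R.~Cheng, \emph{Profiles, linear spaces, and unirationality of complete intersections}, arXiv:2508.08395.
\bibitem[GV87]{GV} A.~Garcia and J.~F.~Voloch, \emph{Wronskians and linear independence in fields of prime characteristic}, Manuscripta Math. 59 (1987), 457--469.
\bibitem[Hru04]{Hru} E.~Hrushovski, \emph{The elementary theory of the Frobenius automorphisms}, arXiv:math/0406514.
\bibitem[Kol96]{Kol} J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Ergeb. Math. Grenzgeb. (3) 32, Springer, 1996.
\bibitem[KMM92]{KMM} J.~Koll\'ar, Y.~Miyaoka and S.~Mori, \emph{Rationally connected varieties}, J. Algebraic Geom. 1 (1992), 429--448.
\bibitem[RW16]{RW} E.~Riedl and M.~Woolf, \emph{Rational curves on complete intersections in positive characteristic}, arXiv:1609.05958.
\bibitem[RR75]{RR} A.~Robinson and P.~Roquette, \emph{On the finiteness theorem of Siegel and Mahler concerning Diophantine equations}, J. Number Theory 7 (1975), 121--176.
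\bibitem[Shi74]{Shi} T.~Shioda, \emph{An example of unirational surfaces in characteristic $p$}, Math. Ann. 211 (1974), 233--236.
\end{thebibliography}

\end{document}
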